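\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,enumerate}
\renewcommand{\phi}{\varphi}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\pf}{^{\mathrm{pf}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\PGL}{\mathrm{PGL}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{REM}[Theorem]{Remark}
\newtheorem{Problem}{Problem}
\newenvironment{Rem}{\begin{REM}\normalfont}{\end{REM}}
\newcommand{\PROOF}[1][]{\noindent\textsc{Proof#1:} }
\newcommand{\END}{\hfill$\square$\medskip}
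\newcommand{\DEF}{\medskip\noindent\textbf{Definition } }

\begin{document}

\title{On the first order theory of the Zariski topology,\\
over fields and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}\footnotetext{{\bf MSC 2020:} 03C60, 06D20, 14A10, 13A15, 03D35}}

\section{Introduction}

The open subsets of an algebraic variety, or of the spectrum of a ring, form a Heyting algebra. Its dual is the lattice $L(X)$ of Zariski closed sets. Darni\`ere and Junker report in \cite{DJ} that their work on free Heyting algebras grew out of the question whether such lattices can be axiomatised or decided. They interpret in a finitely generated free Heyting algebra the Kripke model from which it is built, and derive its automorphism group and results on elementary equivalence. This paper does the same for the lattices $L(X)$, where the object to be recovered is the scheme $X$ itself.

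Two lines of research bear on this. In model theory, the lattice of closed subsets of $K^n$ is known to interpret arithmetic if $K$ is algebraically closed and $n\ge2$ (Tressl \cite{Tr}, after Grzegorczyk \cite{Gr}). For the projective plane over an algebraically closed field of characteristic $0$, Berarducci and Gallinaro \cite{BG} also recover the field with its finite subsets. In geometry, Koll\'ar, Lieblich, Olsson and Sawin \cite{Ko,KLOS} show that a normal projective variety in characteristic $0$ is determined by its topological space if the dimension is at least $4$, at least $3$ over finitely generated fields, or at least $2$ over uncountable fields. Castle and O'Gorman \cite{CO} treat quasi-projective varieties over uncountable algebraically closed fields of any characteristic. No such result holds for curves. Nor does it hold in dimension $2$ over $\Z$ or over algebraic extensions of finite fields: by Wiegand \cite{Wi}, the spectra of $\Z[x]$ and of all the rings $\overline{\mathbb F}_p[x,y]$ are homeomorphic.

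We show that these are the only exceptions, and that the reconstruction can be done in first order logic. Let $X$ be an integral separated scheme of finite type over a field or over $\Z$. Call it \emph{admissible} if $\dim X\ge3$, or if $X$ is a surface over a field that is not algebraic over a finite field. For admissible $X$ we prove the following.
\begin{itemize}
\item If $X$ is of finite type over $\Z$, then $L(X)$ is bi-interpretable with arithmetic. If $X$ is geometrically irreducible over an infinite perfect field, then $L(X)$ is bi-interpretable with this field together with its finite subsets (Theorem~\ref{T-biint}).
\item Every homeomorphism from $X$ to another such scheme comes from an isomorphism of the normalisations, or of their perfections in positive characteristic (Theorem~\ref{T-rec}). The schemes need not be proper or quasi-projective.
\item If $X$ is normal and of finite type over $\Z$, over a finitely generated field or over the algebraic closure of one, then a single sentence about $L(X)$ characterises $X$ up to perfection (Corollary~\ref{C-sentence}). Over algebraically closed fields we classify the lattices $L(X)$ up to elementary equivalence (Corollary~\ref{C-equiv}).
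\end{itemize}
For example, let $R\supseteq\Z$ be a finitely generated normal domain of Krull dimension at least $3$. Then one sentence in the language of Heyting algebras singles out $R$ among all finitely generated normal domains, and every automorphism of the ordered set of prime ideals of $R$ is induced by a ring automorphism.

The plan is the following. Section~\ref{S-basic} fixes notation and collects what we need about pencils. Section~\ref{S-glue} is the core of the paper: it shows that one formula of lattice theory forces the existence of rational functions. Section~\ref{S-csq} deduces that pencils, and the fibres over prime numbers, can be read off from the lattice. Section~\ref{S-rec} reconstructs the scheme, Section~\ref{S-mt} contains the model theory, and Section~\ref{S-last} discusses what remains open.

Several ideas are borrowed. Our formula is a variant of Koll\'ar's linking of divisors, and Hilbert's and N\'eron's specialisation theorems already play a part in \cite{Ko}. Pencils are also the intermediate step in \cite{BT} and \cite{KLOS}. The passage from bi-interpretability to a single axiom is modelled on the case of rings \cite{AKNS}. The main new point is to link along three disjoint fibres of one fibration by curves. The obstruction then lies in a finitely generated group of sections of a generalised Jacobian, and no assumption on the boundary of $X$ or on the size of the field is needed.

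\section{Basic facts about closed sets and pencils}\label{S-basic}

\subsection{Definitions and notations}

The schemes $X$, $X'$ are always integral, separated, of dimension at least $2$, and of finite type over a field or over $\Z$. Over a field we speak of a \emph{variety}. A scheme of finite type over $\Z$ that is not a variety is \emph{arithmetic}. ``Almost all'' means all but finitely many, and definability and interpretability are meant with parameters.

We write $F$ for the function field of $X$, and $R\pf$ for the perfect closure of a domain $R$ (so $R\pf=R$ in characteristic $0$). The \emph{constant field} $K$ is the algebraic closure in $F\pf$ of the ground field, or of $\Q$ if $X$ is arithmetic. The normalisation of $X$ in $F\pf$ is denoted by $X^\dagger$. If $X$ is normal, then $X^\dagger$ is homeomorphic to $X$, and equal to $X$ in characteristic $0$. A \emph{Frobenius power} is a map $a\mapsto a^q$, where $q=1$ in characteristic $0$ and $q\in p^{\Z}$ in characteristic $p$. The letter $q$ always denotes such an exponent.

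Isomorphisms $L(X)\to L(X')$ are the same as homeomorphisms $\Phi:X\to X'$. We write $Z'$ for $\Phi(Z)$, and $F',K'$ for the fields attached to $X'$. A \emph{prime divisor} is a maximal proper irreducible closed set, and a \emph{hypersurface} is a finite, possibly empty, union of prime divisors. These notions are first order in $L(X)$, as are closed points, irreducible components, and the closure of the union of a definable family. A set of prime divisors is infinite iff its union is dense, so this is first order too. For $U$ open we identify $L(U)$ with the definable set of closed sets all of whose components meet $U$.

\DEF
$X$ is \emph{good} if it is affine and regular and, in the case of a variety, its ground field is $K$. We put $X_K=X$ for a good variety, and $X_K=X\otimes\Q$ for a good arithmetic scheme. In both cases $X_K$ is smooth and geometrically integral over the perfect field $K$.

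\begin{Rem}\label{R-good}
The complement of a hypersurface in a good scheme is good, and every dense open set contains such a complement. Every $X$ has a normal dense open set $U$ with $U^\dagger=U_1^\dagger$ for some good $U_1$. (For a variety, adjoin $K$ to the ring of a normal affine open set, and shrink.) So a homeomorphism $X\to X'$ restricts to a homeomorphism of good schemes with the same fields $F\pf,K$ and $(F')\pf,K'$, and these can be taken arbitrarily small.
\end{Rem}

\begin{Lemma}\label{L-sep}
Let $X$ be affine, $\xi$ a closed point, and $\mc P$ a set consisting of almost all prime divisors through $\xi$. Then $\bigcap\mc P=\{\xi\}$.
\end{Lemma}

\PROOF
Let $\xi_1\ne\xi$ be a closed point. By prime avoidance some regular function vanishes at $\xi$, but neither at $\xi_1$ nor on any of the omitted divisors through $\xi$. A component through $\xi$ of its zero set is in $\mc P$ and misses $\xi_1$.
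\END

\subsection{Results from the literature}

We use freely generic flatness and the constructibility theorems of \cite[\S9]{EGA}. In particular, a morphism with geometrically irreducible generic fibre has irreducible fibres over a dense open set.

\begin{Fact}[{\cite[Chapters 2, 6 and 9]{La}}]\label{F-fin}
\begin{enumerate}[{\bf(a)}]
\item[]
\item If $Y$ is integral and of finite type over a field $k$, and $k_1$ is the algebraic closure of $k$ in $\OO(Y)$, then $\OO(Y)^\times/k_1^\times$ is free of finite rank.
\item Let $N$ be a finitely generated field. Then $N^\times$ is the product of a finite group and a free abelian group, and the Picard group of a smooth projective curve over $N$ is finitely generated (Mordell--Weil--N\'eron).
\item Let $k$ be an infinite finitely generated field and $B\subseteq\A^1_k$ dense and open. Given finitely many connected finite \'etale covers of $B$, there are infinitely many $b\in B(k)$ over which each of them has only one point (Hilbert).
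\end{enumerate}
\end{Fact}

\begin{Fact}[\cite{Po}]\label{F-Poonen}
Let $x$ be a non-constant regular function on an integral scheme $Y$ of finite type over a perfect field $K$. The closed points $\xi$ with residue field $K(x(\xi))$ are dense in $Y$.
\end{Fact}

(One reduces to a plane curve $r(x,y)=0$. By Euclid's argument, the polynomials $r(x,h(x))$ with $h\in K[x]$ have infinitely many prime factors.) Applied to a Galois closure, the fact shows that a finite \'etale cover of a smooth curve over $K$ splits completely over infinitely many closed points.

\subsection{Pencils}

Let $X$ be good. A prime divisor is \emph{geometric} if it meets $X_K$, and \emph{arithmetic} otherwise. For $f\in F\setminus K$ let $\mc R_f$ be the set of geometric prime divisors on which $f$ is a root of unity. This set is infinite, because $f$ omits only finitely many values in $\overline K$. In particular, for a good variety, $K$ is the largest subfield of $\OO(X)\pf$.

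\DEF
Suppose $\dim X_K\ge2$. A \emph{pencil} is a field $E$ with $K\subseteq E\subseteq F$, of transcendence degree $1$ over $K$ and algebraically closed in $F$. The pencil containing $f\in F\setminus K$ is $E_f$. A \emph{member} of $E$ is a geometric prime divisor $P$ whose valuation $v_P$ is non-trivial on $E$.

\medskip
Thus a geometric $P$ fails to be a member of $E_f$ iff $f$ is a unit at $P$ whose residue is transcendental over $K$. Let $C_E$ be the smooth projective curve with function field $E$. The rational map $\pi_E:X_K\dashrightarrow C_E$ is defined outside a closed set of codimension at least $2$, and the members are the closures of the components of its closed fibres. Its generic fibre is geometrically irreducible, so there is exactly one member over almost every closed point. The \emph{degree} of a member is the degree over $K$ of its image in $C_E$.

\begin{Lemma}\label{L-pencil}
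Let $X$ be a good variety.
\begin{enumerate}[{\bf(a)}]
\item Distinct pencils have only finitely many common members.
\item Let $\mc F$ be an infinite set of prime divisors, almost all of which are members of $E$. A prime divisor $P$ is a member of $E$ iff the union of the $P\cap Q$ with $Q\in\mc F\setminus\{P\}$ is not dense in $P$.
\item For pencils $E_1\ne E_2$ there is an integer $e\ge1$ with the following property. Let $U$ be a sufficiently small dense open set and $\{i,j\}=\{1,2\}$. For almost every member $P$ of $E_i$, the number of irreducible components of $P\cap Q\cap U$ is at most $e\deg P$ for almost all members $Q$ of $E_j$, with equality for infinitely many $Q$.
\end{enumerate}
\end{Lemma}

\PROOF
(a) The map to $C_{E_1}\times C_{E_2}$ is dominant, so on a dense open set its closed fibres have codimension $2$. A common member cannot meet this open set.

(b) Let $P_0$ be the part of $P$ where $\pi_E$ is defined. If $P$ is a member, then $P_0$ is disjoint from almost all $Q\in\mc F$. Otherwise $\pi_E(P_0)$ is cofinite, so almost all $Q\in\mc F$ cut out on $P_0$ non-empty, pairwise disjoint sets of codimension $1$.

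(c) Let $Y$ be the normalisation of $C_{E_1}\times C_{E_2}$ in the separable algebraic closure of $E_1E_2$ in $F$, and let $e$ be its degree. The generic fibre of $X\dashrightarrow Y$ is geometrically irreducible. So for small $U$ there is a dense open $\Omega\subseteq C_{E_1}\times C_{E_2}$ over which $Y$ is \'etale and all fibres of $U\to Y$ are non-empty and irreducible. Say $i=1$, and let $P,Q$ lie over $s,t$. For almost all $s$, and then for almost all $t$, we have $s\times t\subseteq\Omega$, and the components of $P\cap Q\cap U$ correspond to the points of $Y$ over $s\times t$. These are the points over $t$ of the cover $Y_s\to C_{E_2}$, which is generically \'etale of degree $e\deg s$. There are at most $e\deg s$ of them, with equality infinitely often by Fact~\ref{F-Poonen}.
\END

\subsection{Simple functions}

In this subsection $X$ is a good variety.

\begin{Lemma}\label{L-regular}
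Let $o$ be a closed point, and let $a_0,\dots,a_r\in\mf m_o$ be linearly independent modulo $\mf m_o^2$. Put $u_i=a_i/a_0$. Then $F$ is a regular extension of $K(u_1,\dots,u_r)$.
\end{Lemma}

\PROOF
The $da_i$ are independent, so the extension is separable. The $a_i$ generate a prime ideal $\mf p$ of $\OO_o$. The order valuation of the regular local ring at $\mf p$ has residue field $\kappa(\mf p)(\bar u_1,\dots,\bar u_r)$, purely transcendental over $\kappa(\mf p)$. This valuation is trivial on $K(u_1,\dots,u_r)$, hence on its algebraic closure $N$ in $F$. So $N$ embeds into $K_1(\bar u_1,\dots,\bar u_r)$ for a finite extension $K_1$ of $K$. By Galois theory $N=K_2(u_1,\dots,u_r)$ with $K_2$ algebraic over $K$, and $K_2\subseteq F$ forces $K_2=K$.
\END

\DEF
A function $u\in F$ is \emph{simple at} the closed point $o$ if $u=a/b$ with $a,b\in\mf m_o$ independent modulo $\mf m_o^2$. It is \emph{simple} if this holds for some $o$. Two functions are \emph{in general position} if each of them is simple at a point where the other is a unit.

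\medskip
For simple $u$ we have $E_u=K(u)$. For almost all $s\in K$ there is a unique member on which $u=s$, and we call it $P_{u,s}$.

\begin{Lemma}\label{L-simple}
\begin{enumerate}[{\bf(a)}]
\item[]
\item Given finitely many functions in $F^\times$ and finitely many closed points, there is a function that is a unit at these points, and is simple at a point where these functions are units.
\item Let $u$ be simple at $o$ and $f\in\OO_o$. Then $f+u$ is simple at $o$, and so is $fu$ if $f$ is a unit at $o$.
\item Let $K$ be infinite and $u$ simple at $o$. Then every $P_{u,s}$ contains $o$, and $u$ is algebraically independent from every $f\in\OO_o\setminus K$.
\end{enumerate}
\end{Lemma}

\PROOF
Part (a) is the Chinese remainder theorem, and (b) is immediate. In (c), $P_{u,s}$ is given near $o$ by $a=sb$. If $f\in\OO_o$ lies in $K(u)$, then it is constant on almost all $P_{u,s}$, always with the value $f(o)$. Hence $f\in K$.
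\END

\section{A gluing formula}\label{S-glue}

\DEF
For closed sets $A$ and $D$, the formula $\Theta(A,D)$ says: for every hypersurface $G$ and all closed sets $Z,W$ with $Z\cap W\subseteq G$, there is a hypersurface $H$ such that, outside $G$,
$$H\cap Z=A\cap Z\qquad\text{and}\qquad H\cap(D\cup W)=\emptyset.$$

This is a first order formula in $L(X)$. Taking $G=W=\emptyset$ and $Z=X$, we see that it implies $A\cap D=\emptyset$.

\begin{Lemma}\label{L-easy}
Let $X$ be good and $f\in\OO(X)\setminus K$, with zero set $A$. Then $\Theta(A,D)$ holds for every finite union $D$ of elements of $\mc R_f$.
\end{Lemma}

\PROOF
Choose $n\ge1$ with $f^n=1$ on $D$. On the affine scheme $X\setminus G$ there is a function $e$ that is $1$ on $Z$ and $0$ on $W$. Then $h=1+e(f^n-1)$ equals $f^n$ on $Z$ and $1$ on $D\cup W$. If $h\ne0$, let $H$ be the closure of its zero set. If $h=0$, then $D\cup W\subseteq G$ and $H=A$ will do.
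\END

We need a converse, and first prove one for a fibred surface.

\begin{Theorem}\label{T-surface}
Let $k$ be a field that is not algebraic over a finite field. Let $S$ be an integral affine surface over $k$, and $t:S\to\A^1_k$ a morphism whose generic fibre $C$ is a smooth geometrically integral curve. Let $A,D$ be disjoint hypersurfaces of $S$ that meet $C$. Suppose that
\begin{itemize}
\item[$(*)$] for all distinct $b_0,b_1,b_2\in k$ there is a hypersurface $H$ with $H\cap S_{b_1}=A\cap S_{b_1}$ and $H\cap(D\cup S_{b_0}\cup S_{b_2})=\emptyset$,
\end{itemize}
where $S_b$ is the fibre over $b$. Then some $g\in\OO(C)$ has zero set $A\cap C$ and equals $1$ on $D\cap C$.
\end{Theorem}

\PROOF
\emph{Step 1: reductions.} The perfect closure of $k(t)$ is the union of the fields $k^{1/q}(t^{1/q})$ with $q\ge1$. Base change to $k^{1/q}[t^{1/q}]$ induces a homeomorphism on $S$ and preserves $(*)$, and a solution $g$ after base change gives the solution $g^q$. So we may assume that $C$ has a smooth completion $\bar C$, and that the points of $\bar C\setminus C$, $A\cap C$ and $D\cap C$ are separable over $k(t)$.

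All these data come from a surface $S^0$ over an infinite finitely generated subfield $k_0$, and $(*)$ descends to $S^0$. Indeed, let $b_0,b_1,b_2\in k_0$, and spread out $H$ to a family of closed subsets of $S^0$ over an integral $k_0$-scheme of finite type. Being of pure dimension $1$ and satisfying the two equations are constructible conditions. So they hold at a closed point, with residue field $k_1$ say. The image of this fibre under the finite surjection $S^0\otimes k_1\to S^0$ is as required. Hence we may assume that $k$ is finitely generated.

Now restrict everything over a small dense open set $B\subseteq\A^1_k$. Then $S=\bar S\setminus\partial$, where $\bar S\to B$ is smooth and projective with geometrically integral fibres, and $\partial,A,D$ are pairwise disjoint and finite \'etale over $B$.

\emph{Step 2: the generalised Jacobian.} Let $J\to B$ classify the line bundles of degree $0$ on the fibres of $\bar S$ together with a trivialisation along $D$. It is an extension of the Jacobian of $\bar S/B$ by a torus \cite[Chapters 8 and 9]{BLR}. So multiplication by a prime $\ell$ different from the characteristic is finite \'etale on $J$. A divisor on $\bar S$ that is disjoint from $D$ and has degree $0$ on the fibres defines an element of $J(B)$, compatibly with restriction to fibres.

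We have $J(B)\subseteq J(k(t))$. The latter is the part of degree $0$ of $\Pic(\bar C,D)$, the group of divisors on $\bar C$ prime to $D$ modulo the divisors of functions equal to $1$ on $D$. The torus splits over a finitely generated field. So Fact~\ref{F-fin}\,(b) shows that every subgroup of finite rank of $J(k(t))$ is finitely generated.

\emph{Step 3: a group of finite rank.} Fix $b_0\in B(k)$, and let $Y$ be the reduced scheme $D\cup S_{b_0}$. Let $\Delta$ be the group of divisors on $\bar S$ generated by the components of $A$ and $\partial$ and by the closures of \emph{all} irreducible curves of $S$ that are disjoint from $Y$. We claim that the image of $\Delta$ in $\Pic(\bar C,D)$ has finite rank.

The closed fibres of $S\to B$ are integral and principal, so $\Pic(S)=\Pic(C)$ is finitely generated. It is therefore enough to consider the principal divisors $\dv_S(h)$ whose support misses $Y$. Such an $h$ restricts to a unit of $Y$. Suppose that a unit of $Y$ is algebraic over $k$ on each component. It equals some $c\in k$ on $S_{b_0}$, hence everywhere, because each component of $D$ meets $S_{b_0}$. So $\OO(Y)^\times/k^\times$ is finitely generated by Fact~\ref{F-fin}\,(a), and it is enough to consider those $h$ that equal $1$ on $Y$. For these, $\dv_S(h)$ has the same class in $\Pic(\bar C,D)$ as a divisor supported on $\partial$. This proves the claim.

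Let $M$ be the group of all $m\in J(B)$ such that some $\ell^nm$ is the class of an element of $\Delta$. By Step~2, $M$ is finitely generated.

\emph{Step 4: specialisation.} This is N\'eron's argument. Up to isomorphism, the cover $[\ell]^{-1}(m)\to B$ depends only on the class of $m$ in the finite group $M/\ell M$. By Fact~\ref{F-fin}\,(c), there are distinct $b_1,b_2\in B(k)\setminus\{b_0\}$ over which every connected component of these covers, of $A$ and of $\partial$ has only one point. Let $b$ be $b_1$ or $b_2$, and let $m\in M$ satisfy $m(b)=0$. Then $0$ is a rational point of $[\ell]^{-1}(m)$ over $b$. Its component has degree $1$, so it is a section $m_1\in M$ with $\ell m_1=m$ and $m_1(b)=0$. Thus the kernel of $M\to J_b(k)$ is $\ell$-divisible. Being finitely generated, it is finite.

\emph{Step 5: conclusion.} Take $H$ as in $(*)$. Its closure $\bar H$ in $\bar S$ belongs to $\Delta$, and it contains no fibre because it misses $D$. Each component $A_i$ of $A$ and $\partial_j$ of $\partial$ cuts out a single reduced point on $\bar S_{b_1}$ and on $\bar S_{b_2}$. So there are integers $a_i>0$ and $c_j,d_j$ such that the divisors
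$$\bar H-\sum a_iA_i-\sum c_j\partial_j\qquad\text{and}\qquad\bar H-\sum d_j\partial_j$$
restrict to the zero divisor on $\bar S_{b_1}$ and on $\bar S_{b_2}$ respectively. Both have degree $0$ on the fibres, and by Step~4 both are torsion in $M$. Hence a positive multiple of $\sum a_iA_i+\sum(c_j-d_j)\partial_j$ is, on $\bar C$, the divisor of a function $g$ that equals $1$ on $D$.
\END

\begin{Prop}\label{P-key}
Let $X$ be good and admissible, and $A$ a hypersurface with a geometric component $A_0$. Let $\mc D$ be an infinite set of prime divisors such that $\Theta(A,D)$ holds for every finite union $D$ of elements of $\mc D$. Then there is $g\in F\setminus K$, vanishing on $A_0$, such that:
\begin{enumerate}[{\bf(a)}]
\item almost all elements of $\mc D$ are in $\mc R_g$;
\item for some finite union $D_0$ of elements of $\mc D$, almost all prime divisors $P$ that satisfy $\Theta(A,D_0\cup P)$ are members of $E_g$.
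\end{enumerate}
\end{Prop}

\PROOF
Let $d=\dim X_K$, and let $o$ be a closed point of $X_K\setminus A_0$. Choose $a_0,\dots,a_{d-1}\in\OO(X_K)$ that form a regular system of parameters at $o$, such that $a_0=1$ on $A_0$ and the other $a_i$ restrict to a separating transcendence basis on $A_0$. Put $t_i=a_i/a_0$. Then $\pi=(t_1,\dots,t_{d-1})$ is a smooth morphism on a principal open set $V\subseteq X_K$ that meets $A_0$. Its generic fibre $C$ is a curve that meets $A_0$, and it is geometrically integral by Lemma~\ref{L-regular}.

Almost all prime divisors disjoint from $A_0$ meet $C$. Indeed, over a dense open set $B\subseteq\A_K^{d-1}$ the fibres of $\pi$ are irreducible and meet $A_0$. By flatness, a prime divisor that meets $\pi^{-1}(B)$ but not $C$ contains such a fibre. Likewise, almost all arithmetic prime divisors are full fibres of $X$ over the ring of integers of $K$, and meet $A_0$.

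Let $S$ be the generic fibre of $(t_1,\dots,t_{d-2})$ on $V$. It is a surface over $k=K(t_1,\dots,t_{d-2})$, and this field is not algebraic over a finite field since $X$ is admissible. The ring of $S$ is a localisation of $\OO(X)$. So if two closed subsets of $S$ are disjoint, their closures in $X$ meet inside a hypersurface $G$ that misses $S$. Therefore $\Theta(A,D)$ implies $(*)$ for the traces of $A,D$ on $S$ and for $t=t_{d-1}$.

For a hypersurface $D$ that meets $C$ and misses $A$, let $N(D)$ be the group of units of $C\setminus A$ that equal $1$ on $D\cap C$. It meets $k(t)^\times$ trivially, so it is free of finite rank. If $\Theta(A,D)$ holds, then $N(D)$ contains a function vanishing on $A_0$, by Theorem~\ref{T-surface}.

Among the finite unions of elements of $\mc D$ that meet $C$, choose $D_0$ with $N(D_0)$ of least rank. Let $g\in N(D_0)$ vanish on $A_0$. For $P\in\mc D$ the group $N(D_0\cup P)$ has finite index in $N(D_0)$. So if $P$ meets $C$, every element of $N(D_0)$ is a root of unity on $P$. This gives (a), and by Lemma~\ref{L-pencil}\,(a) also $N(D_0)\subseteq E_g$. Finally let $P$ be any prime divisor that meets $C$ and satisfies $\Theta(A,D_0\cup P)$. Then a non-constant element of $N(D_0)$ equals $1$ on $P$, which gives (b).
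\END

\section{Some consequences}\label{S-csq}

\subsection{The arithmetic divisors}

Distinct roots of unity can become equal modulo $p$. This is how the lattice sees the fibres over prime numbers.

\DEF
Let $\mc F$ be a set of prime divisors. A prime divisor is \emph{special for $\mc F$} if it contains infinitely many points of codimension $2$ in $X$, each of which lies on infinitely many elements of $\mc F$.

\begin{Lemma}\label{L-special}
Let $X$ be good and admissible, $g\in F\setminus K$, and $\mc F$ a set of prime divisors almost all of which are members of $E_g$.
\begin{enumerate}[{\bf(a)}]
\item If $X$ is a variety, no prime divisor is special for $\mc F$.
\item If $X$ is arithmetic, every special geometric divisor is a member of $E_g$. If moreover $\mc F\supseteq\mc R_g$, almost all arithmetic divisors are special.
\end{enumerate}
\end{Lemma}

\PROOF
View $g$ as a rational map to $\PP^1_K$ or $\PP^1_\Z$. It is defined at almost all points $\zeta$ of codimension $2$. It sends the members of $E_g$, finite-to-one, to closed points of $\PP^1_K$ or $\PP^1_\Q$. If such a $\zeta$ lies on infinitely many members, then $g(\zeta)$ is in the closure of two of these points. This is impossible in case (a). In case (b) it makes $g(\zeta)$ a closed point of $\PP^1_\Z$. A geometric divisor $P$ that is not a member dominates $\PP^1_\Z$. By generic flatness, only finitely many of its points of codimension $1$ go to closed points, so $P$ is not special.

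For the last assertion, let $g:V\to\A^1_\Z$ be flat on the dense open set $V$, and let $P$ be an arithmetic divisor over $p$ that meets $V$. Then $g$ is not constant on $P$, so it is a root of unity at infinitely many points $\zeta$ of codimension $1$ in $P\cap V$. If $g(\zeta)$ has order $n$, it is a zero of the cyclotomic polynomials of all the orders $np^j$. By flatness, each of them gives an element of $\mc R_g$ through $\zeta$.
\END

\subsection{Definability and invariance}

\begin{Prop}\label{P-def}
Let $X$ be good and admissible.
\begin{enumerate}[{\bf(a)}]
\item If $X$ is a variety, the set of members of any pencil is definable in $L(X)$, and so is the set of its members of degree $1$.
\item If $X$ is arithmetic, the set of arithmetic prime divisors is definable in $L(X)$.
\end{enumerate}
\end{Prop}

\PROOF
Let $f\in\OO(X)\setminus K$. Replacing $f$ by some $f^n-1$, we may assume that its zero set $A$ has a geometric component. By Lemma~\ref{L-easy}, Proposition~\ref{P-key} applies to $\mc D=\mc R_f$, and $E_g=E_f$ by Lemma~\ref{L-pencil}\,(a). So the prime divisors $P$ with $\Theta(A,D_0\cup P)$ form a definable set $\mc F_f\supseteq\mc R_f$, almost all of whose elements are members of $E_f$.

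(a) Every pencil contains a non-constant regular function on some good open subset, so we get a definable set to which Lemma~\ref{L-pencil}\,(b) applies. This defines the members. Lemma~\ref{L-pencil}\,(c) then defines those of degree $1$, up to finitely many exceptions that can be named by parameters.

(b) Take $f_1,f_2$ in distinct pencils. By Lemmas~\ref{L-special} and~\ref{L-pencil}\,(a), the definable set of divisors that are special for both $\mc F_{f_1}$ and $\mc F_{f_2}$ differs from the set of arithmetic divisors by a finite set.
\END

\begin{Prop}\label{P-inv}
Let $\Phi:X\to X'$ be a homeomorphism of good schemes, with $X'$ admissible.
\begin{enumerate}[{\bf(a)}]
\item $X$ is admissible.
\item If $X$ is arithmetic, then so is $X'$, and $P'$ is arithmetic for almost all arithmetic prime divisors $P$.
\item If $X$ and $X'$ are varieties, there is a bijection $E\mapsto E'$ between their pencils such that $\Phi$ maps the members of $E$ onto those of $E'$. If $K$ and $K'$ are infinite, then $\deg P'=\deg P$ for almost all members $P$ of each pencil.
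\end{enumerate}
\end{Prop}

\PROOF
Let $A_0'$ be a geometric prime divisor of $X'$, and let $f\in\OO(X)\setminus K$ vanish on $A_0$. Since $\Phi$ preserves $\Theta$, Lemma~\ref{L-easy} and Proposition~\ref{P-key} give $g\in F'\setminus K'$, vanishing on $A'_0$, such that
\begin{equation}\label{E-roots}
P'\in\mc R_g\quad\text{for almost all }P\in\mc R_f.
\end{equation}

(a) Otherwise $X'$ is a surface over $K'$, and the residue fields of the closed points of $X$ are algebraic over finite fields. Consider a dense open set on which $f$ is a flat map to the affine line and has no zero. Each of its closed points lies on an element of $\mc R_f$. By \eqref{E-roots}, $g$ is a root of unity at all closed points of a dense open subset of $X'$. But there $g$ takes almost all values in $K'$, and $K'$ is not algebraic over a finite field. This is a contradiction.

(b) By Lemma~\ref{L-special}, for almost all arithmetic $P$ the divisor $P'$ is special for $\Phi(\mc R_f)$. By the same lemma and \eqref{E-roots}, $X'$ is arithmetic, and each such $P'$ is arithmetic or a member of $E_g$. Repeat this with an $A_0'$ that is not a member of $E_g$. We obtain a different pencil, and conclude by Lemma~\ref{L-pencil}\,(a).

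(c) Given $E$, apply \eqref{E-roots} to a suitable $f\in E$ on a good open subset. Then infinitely many members of $E$ go to members of $E':=E_g$. By Lemma~\ref{L-pencil}\,(b), the members of $E$ and $E'$ correspond exactly. By symmetry, $E\mapsto E'$ is a bijection.

Now apply Lemma~\ref{L-pencil}\,(c) to $E_1,E_2$ and to $E_1',E_2'$, with corresponding open sets. It gives $e\deg P=e'\deg P'$ for almost all members of $E_1$ and of $E_2$. Hence there is one constant $\lambda$ such that $\deg P'=\lambda\deg P$ for almost all members of each pencil. If $K$ is infinite, the pencil of a simple function has infinitely many members of degree $1$, so $\lambda\ge1$. If $K'$ is infinite, then likewise $\lambda\le1$.
\END

\section{Reconstructing the scheme}\label{S-rec}

\begin{Theorem}\label{T-rec}
Let $\Phi:X\to X'$ be a homeomorphism, where $X$ or $X'$ is admissible. Then $\Phi$ lifts to an isomorphism of schemes $X^\dagger\to X'^\dagger$, which is unique up to a Frobenius power and identifies the constant fields. In particular, if $X$ and $X'$ are normal and $X$ has characteristic $0$, then $\Phi$ underlies a unique isomorphism $X\to X'$.
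\end{Theorem}

In the next two subsections, $X$ and $X'$ are good admissible varieties, $K$ and $K'$ are infinite, and $\Phi$ is fixed.

\subsection{The constant field}

\begin{Lemma}\label{L-Frob}
\begin{enumerate}[{\bf(a)}]
\item[]
\item If a ring endomorphism $\theta$ of $K$ agrees almost everywhere with some $r\in K(T)\pf$, then $r=T^q$ and $\theta$ is the corresponding Frobenius power.
\item An endomorphism of the scheme $X^\dagger$ that fixes every point is a Frobenius power.
\end{enumerate}
\end{Lemma}

\PROOF
(a) By Zariski density, $r$ is multiplicative and additive. The first property makes it a power of $T$, and the second determines the possible exponents. Two additive maps that agree almost everywhere are equal.

(b) Let $\theta$ be the induced endomorphism of $F\pf$. It maps $K$ into $K$, the largest subfield of $\OO(X)\pf$. Let $u$ be simple. As $u-s$ vanishes on $P_{u,s}$, so does $\theta(u)-\theta(s)$. By Lemma~\ref{L-pencil}\,(a), $\theta(u)=r(u)$ for some $r\in K(T)\pf$, and $r(s)=\theta(s)$ for almost all $s$. So $\theta(u)=u^q$, where $q$ is determined by $\theta|_K$. By Lemma~\ref{L-simple}, every element of $F^\times$ is a quotient of simple functions.
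\END

\begin{Prop}\label{P-sigma}
There is an isomorphism $\sigma:K\to K'$ with the following property. For every simple $u\in F$ there is $u'\in(E_u')\pf$ such that, for all closed points $\xi$ of a dense open set depending on $u$,
$$u(\xi)\in K\ \Longrightarrow\ u'(\xi')=\sigma(u(\xi)).$$
\end{Prop}

\PROOF
\emph{Step 1: coordinates.} Let $u$ be simple at $o$. The point $o'$ lies on infinitely many members of $E'_u$, so $\pi_{E_u'}$ is not a morphism. By Weil's extension theorem for maps to abelian varieties, $C_{E_u'}$ has genus $0$. It has rational points by Proposition~\ref{P-inv}\,(c), so $E_u'=K'(u^*)$ for some $u^*$. The same proposition gives a bijection $\alpha_u$ between cofinite subsets of $K$ and $K'$ such that, on a dense open set, $u(\xi)\in K$ iff $u^*(\xi')\in K'$, and in that case $u^*(\xi')=\alpha_u(u(\xi))$.

\emph{Step 2: sums and products.} Let $x,y$ be in general position, and let $z=x*y$, where $*$ is addition or multiplication. By Lemma~\ref{L-simple}, $z$ is simple, and $y$ is algebraically independent from $x$ and from $z$. So $y^*$ is independent from $x^*$ and from $z^*$. Consider the image of a small dense open set under $(x^*,y^*,z^*)$. By Step~1 it has at most one point over each rational point of the first two coordinates, and this point is rational. As $K'$ is infinite, $z^*$ is purely inseparable over $K'(x^*,y^*)$. In the same way, $x^*$ is purely inseparable over $K'(z^*,y^*)$.

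Thus $x^*$ and $z^*$ generate the same perfect field over $N=K'(y^*)\pf$. Hence $z^*=M((x^*)^q)$ with $M\in\PGL_2(N)$, where $q$ refers to the characteristic of $K'$. Specialising $y^*$ to $\alpha_y(t)$, we get $M_t\in\PGL_2(K')$ for almost all $t\in K$, with
\begin{equation}\label{E-web}
\alpha_z(s*t)=M_t\big(\alpha_x(s)^q\big)\qquad\text{on a dense open subset of }K^2.
\end{equation}

\emph{Step 3: the affine group.} Fix a general $t_0$, and compare \eqref{E-web} at $(s*b,t_0)$ and at $(s,b*t_0)$. We find $\rho_b\in\PGL_2(K')$ such that $\alpha_x(s*b)=\rho_b(\alpha_x(s))$ for $(s,b)$ in a dense open set. Consider the affine bijections $\gamma$ of $K$ for which $\alpha_x\gamma\alpha_x^{-1}$ agrees almost everywhere with some $\rho(\gamma)\in\PGL_2(K')$. They form a group that contains almost all translations and almost all dilations. So it is the whole affine group, and $\rho$ is an injective homomorphism.

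By the Lie--Kolchin theorem, $\rho$ maps a subgroup of finite index into a Borel subgroup over $\overline{K'}$. This subgroup of finite index contains a non-trivial translation and a non-trivial dilation. Their commutator is a non-trivial translation with unipotent image. The unique fixed point of this image is rational because $K'$ is perfect, and after a change of $x^*$ it is $\infty$. All translations commute, so $\rho$ sends the translation by $b$ to a translation, say by $\sigma_x(b)$. Dilations normalise the translations, so their images are affine. Hence $\sigma_x(ab)=\chi(a)\sigma_x(b)$ for some function $\chi$. Scale $x^*$ so that $\sigma_x(1)=1$. Then $\chi=\sigma_x$, and $\sigma_x$ is a field embedding.

Now $\alpha_x(s+b)=\alpha_x(s)+\sigma_x(b)$ on a dense open set, so $\alpha_x-\sigma_x$ is constant almost everywhere. After translating $x^*$ we have $\alpha_x=\sigma_x$ almost everywhere. The image of $\sigma_x$ is a cofinite subfield, hence equal to $K'$.

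\emph{Step 4: comparison.} Normalise $u^*$ in this way for every simple $u$. For $z=x+y$, equation \eqref{E-web} shows that the automorphism $\sigma_x(s)^q\mapsto\sigma_z(s)$ of $K'$ agrees almost everywhere with a rational function. By Lemma~\ref{L-Frob}\,(a), $\sigma_z$ and $\sigma_x$ differ by a Frobenius power. By symmetry, so do $\sigma_z$ and $\sigma_y$. Any two simple functions are in general position with a common third one. So if $\sigma$ is one of the $\sigma_u$, then for every simple $u$ a suitable power $u'=(u^*)^q$ is as required.
\END

\subsection{The function field}

\begin{Lemma}\label{L-embed}
$\sigma$ extends to a field embedding $\phi:F\to(F')\pf$ with $\phi(u)=u'$ for all simple $u$.
\end{Lemma}

\PROOF
If $u,v$ are simple and algebraically independent, the closed points where both have values in $K$ are dense. Therefore $(uv)'=u'v'$ if $uv$ is simple, and $(u+v)'=u'+v'$ if $u+v$ is simple. Similarly $(cu)'=\sigma(c)u'$ for $c\in K^\times$.

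For $f\in F^\times$, choose $u$ simple at a point $o$ where $f$ is a unit, and put $\phi(f)=(fu)'/u'$. Let $v$ be a unit at $o$, and simple at a point where $f$ and $u$ are units. By Lemma~\ref{L-simple},
$$(fu)'v'=(fuv)'=(fv)'u'.$$
Two choices of $u$ admit a common $v$, so $\phi$ is well defined. It extends $\sigma$ and $u\mapsto u'$. If $f$ and $g$ are units at $o$, then
$$\phi(fg)=\frac{(fgu)'}{(gu)'}\cdot\frac{(gu)'}{u'}=\phi(f)\phi(g).$$
If $f\notin K$, and $f$ and $f+1$ are units at $o$, then $fu$ and $u$ are independent and their sum is simple. Hence $\phi(f+1)=\phi(f)+1$. With $\phi(0)=0$, it follows that $\phi$ is additive.
\END

\begin{Prop}\label{P-good}
$\Phi$ underlies an isomorphism $X^\dagger\to X'^\dagger$.
\end{Prop}

\PROOF
Let $P$ be a prime divisor, and put $w=v_{P'}\circ\phi$. As $\dim X=\dim X'$, the field $(F')\pf$ is algebraic over $\phi(F)$, so $w$ is a valuation of rank $1$ on $F$. Suppose that it is not equivalent to $v_P$. By approximation there is $f$ with $w(f)>0$ and with transcendental residue at $P$, and there is $g\ne0$ with $w(g)>0$ and $v_P(g)>0$. Let $u_0$ be simple at a point where $f$ and $g$ are units. For large $n$, the simple function $u=f+g^nu_0$ has the same two properties as $f$. Then $P$ is not a member of $E_u$. But $v_{P'}(u')>0$, so $P'$ is a member of $E'_u$. This contradicts Proposition~\ref{P-inv}\,(c).

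Hence $\phi$ maps $\OO(X)$ into $\OO(X')\pf$, and $\Phi$ maps the zero set of each $f\in\OO(X)$ onto that of $\phi(f)$. So $\phi$ defines a morphism $X'^\dagger\to X^\dagger$ with underlying map $\Phi^{-1}$. By symmetry there is a morphism with underlying map $\Phi$. Both composites are automorphisms by Lemma~\ref{L-Frob}\,(b).
\END

\subsection{The general case}

\PROOF[ of Theorem~\ref{T-rec}]
\emph{Step 1: an isomorphism on a dense open set.} For this step we may assume that $X$ and $X'$ are good (Remark~\ref{R-good}). By Proposition~\ref{P-inv}, both are admissible, and both are varieties or both are arithmetic. Varieties with infinite constant fields are covered by Proposition~\ref{P-good}.

If both are arithmetic, then after removing finitely many divisors, $\Phi$ matches the arithmetic divisors. So it restricts to a homeomorphism of the generic fibres over $\Z$. If both are varieties and, say, $K$ is finite, choose a pencil $E$. After shrinking, $\pi_E$ and $\pi_{E'}$ are morphisms, and $\Phi$ restricts to a homeomorphism of their generic fibres. In both cases the generic fibres are admissible varieties over infinite fields. So on dense open subsets of them, $\Phi$ is induced by an isomorphism $\phi:F\pf\to(F')\pf$. In the second case $\phi$ maps $E\pf$ onto $(E')\pf$. Hence $K'$ is algebraic over the prime field, and $\phi(K)=K'$.

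In both cases $X$ and $X'$ are now of finite type over $\Z$. So $\phi$ spreads out to an open immersion $\Psi:V^\dagger\to X'^\dagger$, for a dense open $V\subseteq X$, and we may assume that $\Psi=\Phi$ on the generic fibre of $V$. Let $\xi\in V$ be closed. By continuity, $\Phi^{-1}\Psi(\xi)$ lies on every prime divisor through $\xi$ that meets the generic fibre. By Lemma~\ref{L-sep} it equals $\xi$. Closed points are dense in every closed set, so $\Psi=\Phi$ on $V$.

\emph{Step 2: the boundary.} We return to the given $X$ and $X'$, and use Step~1 to identify $F\pf$ with $(F')\pf$, $K$ with $K'$, and $V^\dagger$ with $V'^\dagger$ for normal dense open sets $V$ and $V'$. Let $\Lambda$ be $K$ for varieties and $\Z$ for arithmetic schemes. Divisors and local rings of $X^\dagger$ can be computed on a normal scheme of finite type over $\Lambda$ with perfection $X^\dagger$, chosen so that the functions at hand are rational on it.

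Fix a closed point $\xi\in X$. Let $R_\xi$ be the intersection of the finitely many local rings of $X^\dagger$ at the points over $\xi$; these rings are the localisations of $R_\xi$ at its maximal ideals. Let $S_\xi$ be the set of $f\in F\pf$ such that each of these local rings contains $f$ or $1/f$. It contains $K$. For $h\ne0$, let $Z(h)$ be the union of the prime divisors of $X$ that meet $V$ and on which $h$ vanishes.

\medskip\noindent\textbf{Claim 1:} A function $f\notin K$ is in $S_\xi$ iff there is a finite set $\Sigma$ of closed points of $\A^1_\Lambda$ such that $\xi\notin Z(m(f))$ for all monic $m\in\Lambda[T]$ without zeros in $\Sigma$.

\medskip
If $f\in S_\xi$, let $\Sigma$ consist of the finite values of $f$ at the points over $\xi$. Then $1/m(f)\in R_\xi$, so $\xi\notin Z(m(f))$. Conversely, let $\Sigma$ be given. For each of the finitely many prime divisors of $X^\dagger$ outside $V$ that is not a pole of $f$, add to $\Sigma$ a closed point in the closure of its image. Choose $m$ monic, non-constant and equal to $1$ on $\Sigma$. Then no zero of $m(f)$ passes through a point over $\xi$. By normality, the local ring at such a point contains $f^j/m(f)$ for $0\le j\le\deg m$. A linear combination of these is $1$, so one of them is a unit. Hence the local ring contains $f$ or $1/f$.

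\medskip\noindent\textbf{Claim 2:} $R_\xi=\{f\mid f+S_\xi\subseteq S_\xi\}$.

\medskip
The inclusion from left to right is clear. Let $f\in S_\xi\setminus R_\xi$. Then $a=1/f$ is regular and vanishes at some point $\eta$ over $\xi$. Choose $b\in R_\xi$ that vanishes at $\eta$, but on none of the zeros of $a$ through $\eta$. Then $1/b\in S_\xi$. On the other hand $f+1/b=(a+b)/ab$ has both a zero and a pole through $\eta$, so it is not in $S_\xi$.

\medskip
The condition in Claim~1 is preserved by $\Phi$, so $S_\xi=S_{\xi'}$. By Claim~2, $R_\xi=R_{\xi'}$. Thus $X^\dagger$ and $X'^\dagger$ have the same local rings over corresponding closed points, and the identification of $V^\dagger$ with $V'^\dagger$ extends to an isomorphism lifting $\Phi$. Uniqueness follows from Lemma~\ref{L-Frob}\,(b), applied to a dense open part of $X$ or of the generic fibre used in Step~1.
\END

\begin{Cor}\label{C-aut}
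If $X$ is normal and admissible, the automorphism group of $L(X)$ is that of the scheme $X^\dagger$, modulo the Frobenius powers.
\end{Cor}

\section{Some model theory of the lattices $L(X)$}\label{S-mt}

For an infinite field $K$, let $\mc W(K)$ be the field with a second sort for its finite subsets, and with the membership relation. We recall what this structure can express (compare \cite{BG}). A binary relation on a finite set $S\subseteq K$ is coded by $S$, an element $c$ for which $(a,b)\mapsto a+cb$ is injective on $S^2$, and the image of the relation under this map. So one can quantify over finite relations. Therefore $\mc W(K)$ interprets, uniformly in $K$, arithmetic $(\mathbb N,+,\cdot)$, finite sequences, polynomials with their evaluation, and membership in polynomial ideals and their radicals.

Suppose $X=X_0\otimes_{k_0}K$, where the field $k_0$ is generated by a finite tuple $c$. We code a closed set by its equations in the charts of a finite affine cover. This interprets $L(X)$ in $(\mc W(K),c)$, by formulae that depend only on $X_0$. In the same way, $L(X)$ is interpreted in arithmetic if $X$ is of finite type over $\Z$. We write $\iota$ for the isomorphism from $L(X)$ to this \emph{coded copy}.

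\subsection{First order definition of the coordinates}

\begin{Theorem}\label{T-biint}
Let $X$ be admissible.
\begin{enumerate}[{\bf(a)}]
\item If $X$ is a geometrically irreducible variety over an infinite perfect field $K$, then $L(X)$ is bi-interpretable with $\mc W(K)$.
\item If $X$ is of finite type over $\Z$, then $L(X)$ is bi-interpretable with $(\mathbb N,+,\cdot)$.
\end{enumerate}
\end{Theorem}

\PROOF
\emph{Step 1: the field.} We begin with (a), and work in a good open subset of $X$. By Lemma~\ref{L-simple} there are simple functions $y_1,\dots,y_n$ that generate $F$ over $K$, and a function $x$ in general position with each of them. Let $u$ range over the simple functions $x$, $y_i$, $x+y_i$ and $xy_i$. For the finitely many $s\in K$ where $P_{u,s}$ is undefined, let it be a new prime divisor chosen at will. By Proposition~\ref{P-def}\,(a), the map $s\mapsto P_{u,s}$ identifies $K$ with a definable set $K_u$. Choose a dense affine open set $U$ on which
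\begin{itemize}
\item each $u$ is regular, and $P_{u,s}\cap U$ is given by $u=s$ for all $s\in K$;
\item each $(x,y_i):U\to\A^2_K$ is flat, hence open;
\item $(x,y_1,\dots,y_n):U\to\A^{n+1}_K$ is an immersion.
\end{itemize}

Let $y=y_i$ and $z=x*y$, where $*$ is the law of the group $(K,+)$ or $(K^\times,\cdot)$. The condition $P_{x,s}\cap P_{y,t}\cap P_{z,r}\cap U\ne\emptyset$ says that $r=s*t$ and that $(s,t)$ lies in the open set $\Omega=(x,y)(U)$. Fix $a\ne0$ such that the lines $s=a$ and $t=a$ meet $\Omega$. Finitely many exceptions can be listed, so $s\mapsto s*a$ is definable both as a map $K_x\to K_z$ and as a map $K_y\to K_z$. Hence the natural bijection $K_y\to K_x$ is definable. So is, on $K_x$, the operation that sends $(s,t)\in\Omega$ to the $r$ with $r*a=s*t$. It follows that almost every translation of the group is definable, hence every translation. Finitely many translates of $\Omega$ cover the square of the group, so $*$ is definable on $K_x$.

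Thus $K_x$ is a definable copy of the field $K$. Its finite subsets correspond to the hypersurfaces whose components are in $K_x$. This interprets $\mc W(K)$ in $L(X)$. The map sending $s$ to the code of $P_{x,s}$ is definable in $\mc W(K)$, so it remains to show that $\iota$ is definable in $L(X)$.

\emph{Step 2: most divisors.} For $h\in K[T]$, let $\Gamma_{i,h}$ be the closed subset of $U$ given by $y_i=h(x)$. Since $(x,y_i)$ is open, $\Gamma_{i,h}$ is the closure in $U$ of
$$\bigcup_{s\in K}P_{x,s}\cap P_{y_i,h(s)}\cap U.$$
So it is definable uniformly from the code of $h$. Call a closed point $\xi\in U$ \emph{basic} if its residue field is $K(x(\xi))$. In this case write $y_i(\xi)=h_i(x(\xi))$, and let $m$ be the minimal polynomial of $x(\xi)$. Then
$$\{\xi\}=\Gamma_{1,h_1+m}\cap\Gamma_{1,h_1}\cap\dots\cap\Gamma_{n,h_n}.$$
Conversely, a closed point of this form is basic, and its code is definable from $m,h_1,\dots,h_n$. Hence the set of basic points and the restriction of $\iota$ to it are definable. By Fact~\ref{F-Poonen}, a prime divisor that meets $U$ and is not a member of $E_x$ is the closure of its basic points. As $\iota$ preserves suprema, it is definable on the set of these divisors.

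\emph{Step 3: all closed sets.} Suppose that $\iota$ is definable on a definable set of prime divisors which contains almost all prime divisors through each closed point of an open set $V$. Lemma~\ref{L-sep}, applied to a finite affine cover of $V$, shows that $\iota$ is definable on the closed points of $V$. Taking suprema, it is definable on $L(V)$. We apply this first with $V=U$. Only finitely many prime divisors miss $U$, so we can apply it again with $V=X$. This proves (a).

\emph{Step 4: schemes over $\Z$.} Choose a good open set $U\subseteq X$. If $X$ is arithmetic, let $Y=U_K$ and $K_1=K$. Otherwise choose a simple function $u$, shrink $U$ until $u$ is a smooth morphism, and let $Y$ be the base change of its generic fibre to $K_1=K(u)\pf$. In both cases $Y$ is a good admissible variety over the infinite field $K_1$, and is homeomorphic to a subspace of $U$. The complement of this subspace is the union of the arithmetic divisors, or of the members of $E_u$. So $L(Y)$ is definable in $L(X)$, by Proposition~\ref{P-def}.

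By (a), $L(X)$ interprets $\mc W(K_1)$, hence arithmetic, and it defines the map sending a closed subset of $Y$ to its equations. Every element of $K_1$ is a $q$-th root of a rational expression in finitely many generators. The evaluation of such expressions is definable in $\mc W(K_1)$, so these equations are definably coded by natural numbers. The passage from the equations of a closed subset of $Y$ to those of its closure in $X$ is arithmetical. Therefore $\iota$ is definable on the prime divisors that meet $Y$, and Step~3 makes it definable on $L(X)$. Finally, a copy of $(\mathbb N,+,\cdot)$ interpreted in arithmetic is definably isomorphic to the original, by recursion.
\END

\subsection{Comparing theories}

\begin{Lemma}\label{L-sentence}
Let $X=X_0\otimes_{k_0}K$ be as in Theorem~\ref{T-biint}\,(a), with $k_0$ generated by the tuple $c$, and suppose $\mc W(K)\models\chi(c)$. There is a sentence $\psi$, true in $L(X)$, such that every $X'$ with $L(X')\models\psi$ is homeomorphic to $X_0\otimes_{k_0}K_1$ for some infinite field $K_1\supseteq k_0$ with $\mc W(K_1)\models\chi(c)$.
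\end{Lemma}

\PROOF
The ideal of relations of $c$ over $\Z$ is finitely generated, so we may add to $\chi$ the statement that the tuple has exactly these relations. Let $\psi$ say that, for some choice of parameters, the formulae from the proof of the theorem define an infinite field $K_1$ of prime divisors, a tuple satisfying $\chi$, and an isomorphism from the lattice onto the corresponding coded copy. Here ``finite subset of $K_1$'' is read as ``closed set whose components are in $K_1$''. Since $X'$ is Noetherian, these are exactly the finite subsets. So the structure interpreted in $L(X')$ is $\mc W(K_1)$, and the coded copy is $L(X_0\otimes_{k_0}K_1)$.
\END

\begin{Cor}\label{C-sentence}
Let $X$ be normal, admissible, and of finite type over $\Z$, over a finitely generated field, or over the algebraic closure of a finitely generated field. There is a sentence $\psi_X$ in the language of lattices such that for every normal $X'$, over $\Z$ or over any field,
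$$L(X')\models\psi_X\iff X'^\dagger\cong X^\dagger.$$
\end{Cor}

\PROOF
By Theorem~\ref{T-rec} it suffices to characterise $X$ up to homeomorphism. If $X$ is a variety with infinite constant field, we may take its ground field to be $K$. We can choose $k_0$ such that $K$ is its perfect closure or its algebraic closure, and let $\chi$ say so. Then $K_1\cong K$ over $k_0$ in Lemma~\ref{L-sentence}. If $X$ is of finite type over $\Z$, let $\psi_X$ say that for some parameters the formulae of Step~4 define an infinite field of prime divisors and an isomorphism onto the coded copy of $L(X)$. As in the lemma, the arithmetic interpreted in $L(X')$ is then the standard one.
\END

\begin{Cor}\label{C-equiv}
Let $X$ and $X'$ be varieties over algebraically closed fields $K$ and $K'$. Let $X$ be admissible, and write $X=X_0\otimes_{k_0}K$ with $k_0$ finitely generated. Then $L(X)\equiv L(X')$ iff both of the following hold:
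\begin{enumerate}[{\bf(a)}]
\item the transcendence degrees of $K$ and $K'$ are equal or both infinite;
\item $X'$ is homeomorphic to $X_0\otimes_{k_0}K'$ for some embedding $k_0\to K'$.
\end{enumerate}
For normal $X$ and $X'$, condition (b) means that $X'^\dagger\cong(X_0\otimes_{k_0}K')^\dagger$.
\end{Cor}

\PROOF
Suppose $L(X)\equiv L(X')$. Apply Lemma~\ref{L-sentence} to the formulae saying that the field is algebraically closed and of transcendence degree exactly $n$, or at least $n$. Each time Theorem~\ref{T-rec} gives $K_1\cong K'$, and (a) and (b) follow. Conversely, if the transcendence degrees are finite and equal, then $K\cong K'$ over $k_0$. If both are infinite, the isomorphisms between finitely generated extensions of $k_0$ give a back-and-forth system between $\mc W(K)$ and $\mc W(K')$. In both cases the coded copies are elementarily equivalent.
\END

This settles the basic example of \cite{DJ} over algebraically closed fields. Let $n\ge3$, or $n=2$ and $K\ne\overline{\mathbb F}_p$. A complete set of invariants for the theory of the lattice of Zariski closed subsets of $K^n$ is given by $n$, the characteristic, and the transcendence degree taken in $\mathbb N\cup\{\infty\}$.

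\section{Further remarks and open problems}\label{S-last}

\subsection{The hypotheses}

Admissibility cannot be dropped from Theorem~\ref{T-rec} or Corollary~\ref{C-sentence}, by \cite{Wi} for affine schemes and by \cite{WK} for projective surfaces. Wiegand \cite{Wi2} asked whether any two affine domains of dimension $2$ over $\Q$ have homeomorphic spectra. By Theorem~\ref{T-rec}, this can only happen if their normalisations are isomorphic.

Koll\'ar \cite[Conjecture 3]{Ko} proposed that in characteristic $0$ and dimension at least $2$, every homeomorphism of seminormal, geometrically irreducible varieties is an isomorphism of schemes. Theorem~\ref{T-rec} proves this for normal varieties. It also proves it for seminormal varieties over algebraically closed fields, because their regular functions are the functions on the normalisation that are constant on its fibres. Over other fields the passage to normalisations is necessary. For example, let $\mf m=(x^2+1,y)\subseteq\mathbb R[x,y]$. The ring $\mathbb R+\mf m$ is seminormal and not normal, and its normalisation $\A^2_{\mathbb R}\to\Spec(\mathbb R+\mf m)$ is a homeomorphism.

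\subsection{Open problems}

Our proofs use closed points of arbitrary degree. If $K$ is not algebraically closed, the lattice of Zariski closed subsets of the set $K^n$ is only a quotient of $L(\A^n_K)$, and our results do not cover it.

\begin{Problem}
For which infinite fields $K$ does the lattice of Zariski closed subsets of $K^n$ interpret $K$?
\end{Problem}

Theorem~\ref{T-surface} rests on the finite generation of units modulo constants, which fails for local rings.

\begin{Problem}
Is a complete normal local domain of sufficiently large dimension determined, up to perfect closure, by the ordered set of its prime ideals?
\end{Problem}

\end{document}
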